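# Asymptotic completeness of Rayleigh scattering in non-relativistic QED, at arbitrary coupling and without infrared cutoff

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove asymptotic completeness below the ionization threshold for atoms and molecules in the standard model of non-relativistic quantum electrodynamics. The photons are massless, there is no infrared cutoff, and the coupling is arbitrary. We assume neither a Fermi golden rule nor a bound on the number of photons. The proof also covers infrared-regular massless spin–boson and Nelson models. Below the threshold we further obtain absence of singular continuous spectrum, local finiteness of the point spectrum, and a time-independent photon bound on a dense set of states.

## 1. Introduction

An atom with too little energy to ionize should emit freely moving photons and settle into a bound state. This statement is *asymptotic completeness of Rayleigh scattering* [HS, FGS]. Golénia [Go], following [BFSS, DJ], proves part of its spectral counterpart: at small coupling and under the Fermi golden rule, the excited levels of a finite system dissolve into absolutely continuous spectrum. The obstacle to the full statement is that finite energy does not limit the number of massless photons.

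### 1.1 Previous results

- Completeness is known for massive bosons or with an infrared cutoff: Dereziński–Gérard [DG] and Fröhlich–Griesemer–Schlein [FGS].
- For massless bosons it is known for a harmonically bound charge in the dipole approximation (Arai [Ar]) and for small perturbations of that model (Spohn [Sp]). Gérard [Ge] obtained partial results for confined Nelson models.
- For massless spin–boson models it is known at small coupling under the Fermi golden rule: De Roeck–Griesemer–Kupiainen [DGK] and Faupin–Sigal [FS]. Both use the photon bound of De Roeck–Kupiainen [DK].
- For atoms in non-relativistic QED, Faupin and Sigal [FS] prove completeness at small coupling, under the Fermi golden rule, *assuming* a time-independent photon bound. They conjecture that such a bound holds on a dense set. In May 2026, Griesemer and Kußmaul [GK] announced a weaker condition that is necessary and sufficient, and described the unconditional problem as open.
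- Absence of singular continuous spectrum is known at arbitrary coupling for confined, linearly coupled models [GGM]. For the standard model, the results I know require small coupling [BFSS, FGSi].

### 1.2 The main theorem

Let $\mathfrak h=\{h\in L^2(\mathbb R^3;\mathbb C^3):k\cdot h(k)=0\}$ and $\omega=|k|$. Let $\mathcal F=\Gamma(\mathfrak h)$ be the bosonic Fock space, with vacuum $\Omega$, number operator $N$ and field energy $H_f=d\Gamma(\omega)$. Inner products are antilinear in the first argument. We write
$$\phi(h)=a(h)+a^*(h),\quad W(h)=e^{a^*(h)-a(h)},\quad h_t=e^{-it\omega}h,\quad \psi_t=e^{-itH}\psi .$$

The standard model for $n_e$ electrons and static nuclei is
$$H=\sum_{j=1}^{n_e}\Big[(p_j+A(x_j))^2+\gamma\,\sigma_j\cdot B(x_j)\Big]+V+H_f\quad\text{on }\ \textstyle\bigwedge^{n_e}L^2(\mathbb R^3;\mathbb C^2)\otimes\mathcal F. \tag{1.1}$$
Here $\gamma\in\mathbb R$, $B=\operatorname{curl}A$, and $A_a(y)=\phi(g_a(y))$ with
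$$g_a(y)(k)=\kappa(|k|)\,|k|^{-1/2}e^{-ik\cdot y}\,\epsilon_a(k/|k|),\qquad \epsilon_a(\theta)=e_a-\theta_a\theta .$$
The ultraviolet cutoff $\kappa$ is any real Schwartz function. It includes the charge and need not vanish at $0$. The potential $V$ is real, permutation symmetric and infinitesimally $\Delta$-bounded. All molecular Coulomb potentials qualify.

We use two published facts about (1.1).

**(F1)** [Hi, HH] With or without antisymmetry, $H$ is self-adjoint on $D(p^2+H_f)$ and bounded below.

**(F2)** [Gr, Theorem 1] Let $\Sigma=\lim_{R\to\infty}\inf\langle\psi,H\psi\rangle$, where the infimum is over unit vectors in the form domain that vanish for $|x|<R$. If $E+\beta^2<\Sigma$, then $e^{\beta|x|}1_{(-\infty,E]}(H)$ is bounded.

The number $\Sigma$ is the ionization threshold. Put $\mathcal H_*=\operatorname{Ran}1_{(-\infty,\Sigma)}(H)$. Let $\mathcal H_b$ be the closed span of the eigenvectors of $H$ in $\mathcal H_*$, and let $H_{\rm as}=H\otimes1+1\otimes H_f$ on $\mathcal H_b\otimes\mathcal F$.

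**Theorem 1.** *For all such $\kappa,\gamma,V$:*

1. *For every $E<\Sigma$, the eigenvectors in $\mathcal H_*$ with eigenvalue at most $E$ span a finite-dimensional space.*
2. *For every eigenvector $\varphi\in\mathcal H_b$ and every $h\in\mathfrak h$, the limits*
$$\Omega_\pm(\varphi\otimes W(h)\Omega)=\lim_{t\to\pm\infty}e^{itH}W(h_t)e^{-itH}\varphi$$
*exist. They define isometries on $\mathcal H_b\otimes\mathcal F$, and $e^{-itH}\Omega_\pm=\Omega_\pm e^{-itH_{\rm as}}$.*
3. *(**Asymptotic completeness.**) $\operatorname{Ran}\Omega_\pm\supset\mathcal H_*$.*
4. *$\sup_{t\ge0}\|N^{1/2}\psi_t\|<\infty$ for all $\psi$ in a dense subspace of $\mathcal H_*$.*

Part 2 constructs the usual wave operators, written on coherent vectors. Their existence is well known. The main new statement is part 3. Part 4 is the bound conjectured in [FS], with a constant depending on the state.

By part 3, $H$ on $\mathcal H_*$ is unitarily equivalent to the part of $H_{\rm as}$ below $\Sigma$. Hence **$H$ has no singular continuous spectrum below $\Sigma$**, and **the scattering operator $\Omega_+^*\Omega_-$ is unitary below $\Sigma$**.

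Theorem 2 below gives the same conclusions for the spin–boson models of [DGK], without small coupling or the golden rule.

The theorems give no convergence rate and do not treat energies above $\Sigma$. They also do not exclude excited bound states, which exist for instance at zero coupling. Excluding those is the role of golden-rule results such as [Go].

### 1.3 Method

Extend the photon energy from $(0,\infty)$ to $\mathbb R$ and take the Fourier transform. Free photons then move at unit speed along a line, whose coordinate $s$ is the conjugate operator $i\partial_r$ of [Go]. This extension is due to Jakšić and Pillet [JP] and was used at zero temperature in [DJ, Ge]. We also use the Fock space factorization of [DG] and a variant of Sigal's generalized Pauli–Fierz transformation [Si]. Estimate (4.4) is a local form of Gérard's sublinear photon bound [Ge].

The new argument has three steps. None uses a Mourre estimate or a time-independent bound on the total photon number.

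1. If the particles and the field in $s<R$ are in a bound state at some time, they remain in it, up to an error that vanishes as $R\to\infty$. The error does not depend on how many photons have already been emitted (Section 6).
2. Time averages of the state converge locally to a density matrix of no larger energy. Its part below $\Sigma$ is carried by bound states (Sections 7 and 8).
3. These facts give $\|\Omega_+^*\psi\|^2\ge c\|\psi\|^2$, with $c>0$ depending only on the energy. Since $\Omega_+\Omega_+^*$ is a projection commuting with $H$, completeness follows.

## 2. A general theorem

Let $\mathfrak g$ be a separable Hilbert space and $\mathfrak h=L^2((0,\infty),d\omega;\mathfrak g)$. Polar coordinates, $h(k)\mapsto\omega\,h(\omega\theta)$, put the photon space in this form. Let
$$\mathcal K=L^2(\mathbb R^m;\mathbb C^d),\qquad \mathcal H=\mathcal K\otimes\mathcal F,$$
where $m=0$ means $\mathcal K=\mathbb C^d$. The model is specified by:

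- functions $G_1,\dots,G_L:\mathbb R^m\to\mathfrak h$, with $L\ge m$;
- Hermitian $d\times d$ matrices $K$ and $M_l$, $m<l\le L$;
- a real $V\in L^1_{\rm loc}$ whose negative part $V_-$ is infinitesimally form bounded by $p^2=-\Delta$.

Put $\pi_l=p_l+\phi(G_l)$ for $l\le m$, and define the form
$$w(\eta,\psi)=\sum_{l\le m}\langle\pi_l\eta,\pi_l\psi\rangle+\langle\eta,(K+V)\psi\rangle+\sum_{l>m}\langle\eta,M_l\phi(G_l)\psi\rangle. \tag{2.1}$$

**(A1)** Each $G_l$ is in $C^1(\mathbb R^m;\mathfrak h)$, and $G_l$, $\nabla G_l$, $\omega^{-1/2}G_l$ are bounded in $\mathfrak h$, uniformly in $x$. There are $\mu\in(\frac12,1)$ and $n\ge0$ such that each $G\in\{G_l,\partial_{x_i}G_l\}$ is $C^3$ in $\omega>0$, with
$$\|\partial_\omega^jG(x,\omega)\|_{\mathfrak g}\le C\langle x\rangle^n\omega^{\mu-j}\langle\omega\rangle^{-4},\qquad 0\le j\le3 .$$

Under (A1), each $\phi(G_l)$ is $H_f^{1/2}$-bounded. So the form $q=w+H_f$ is closed and bounded below on
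$$Q=D(|p|)\cap D(V_+^{1/2})\cap D(H_f^{1/2}),$$
and its form norm is equivalent to the natural norm of $Q$. Let $H$ be the associated self-adjoint operator.

**(A2)** $D(H)\subset D(H_f)$.

Let $\mathsf P$ be an orthogonal projection on $\mathcal K$ that commutes with $H$. It encodes the particle statistics. Put $\mathcal H_E=\operatorname{Ran}\mathsf P1_{(-\infty,E]}(H)$, and fix $\Sigma\le\infty$ such that the following holds.

**(A3)** For all $E<\Sigma$ and $k\ge0$, the operator $\langle x\rangle^k:\mathcal H_E\to\mathcal H$ is bounded.

**Theorem 2.** *Under (A1)–(A3), conclusions 1–4 of Theorem 1 hold with $\mathcal H_*=\operatorname{Ran}\mathsf P1_{(-\infty,\Sigma)}(H)$.*

**Spin–boson and Nelson models.** Consider form factors $v$ on $\mathbb R^3$ with bounded support and
$$|\partial_{|k|}^jv(k)|\le C|k|^{\nu-j}\quad(j\le3)\qquad\text{for some }\nu>-\tfrac12 .$$
This class contains that of [DGK], and the size of $v$ is arbitrary.

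For $H=K+H_f+\sum M_l\phi(v_l)$, Theorem 2 applies with $m=0$, $\mathsf P=1$ and $\Sigma=\infty$, so $\Omega_\pm$ are unitary. It also applies to the Nelson model $-\Delta+V+H_f+\sum_j\phi(e^{-ik\cdot x_j}v)$, where (A3) follows from [Gr, Theorem 1]. In both cases (A2) follows from the Kato–Rellich theorem.

The exponent is sharp in this generality. If $v=|k|^{-1/2}$ near $0$, the van Hove operator $H_f+\phi(v)$ has no eigenvectors.

### Proof of Theorem 1 from Theorem 2

Consider (1.1) without antisymmetry, and let $\mathsf P$ be the antisymmetrizer. In polar coordinates,
$$g_a(y)=\omega^{1/2}\kappa(\omega)e^{-i\omega\theta\cdot y}\epsilon_a(\theta).$$
This just fails (A1), so we change gauge. Set
$$f(x)=\omega^{-1/2}\kappa(\omega)\sum_{j,a}\sin(\omega x_{j,a})\,\epsilon_a(\theta),\qquad U=e^{i\phi(f(x))}.$$

The map $f$ is $C^1$ for the norm $\|f\|+\|\omega^{-1/2}f\|$, with bounded derivative. Also $\omega f$ and $\omega^{1/2}f$ are bounded in $\mathfrak h$. Since $f$ and $\epsilon_a$ are real and even in $\theta$, the inner products $\langle f(x),f(x')\rangle$ and $\langle f(x),g_a(y)\rangle$ are real. The Weyl relations therefore show that $U$ commutes with $A$ and $B$, and that
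$$Up_{j,a}U^*=p_{j,a}-\phi(\partial_{j,a}f),\qquad UH_fU^*=H_f+\phi(-i\omega f)+\|\omega^{1/2}f\|^2 .$$
In particular, $U$ and $U^*$ preserve $Q$ and $D(H_f)$.

Thus $UHU^*$ has the form $w+H_f$, with the bounded function $\|\omega^{1/2}f(x)\|^2$ added to $V$. Its minimal couplings are
$$G_{j,a}=\omega^{1/2}\kappa(\omega)\big(e^{-i\omega\theta\cdot x_j}-\cos\omega x_{j,a}\big)\epsilon_a(\theta).$$
Its linear couplings are $-i\omega f$ and those of $B$. Each coupling equals $\omega^{3/2}\kappa(\omega)$ times a smooth function of $(x,\omega)$ with polynomially bounded derivatives. The uniform bounds in (A1) are immediate from the formulas. Hence (A1) holds for every $\mu\in(\frac12,1)$.

The operator $U$ commutes with $\mathsf P$ and with functions of $x$. So (F1) gives (A2), and (F2) gives (A3).

It remains to undo the transformation. Since $h_t\rightharpoonup0$, dominated convergence gives
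$$UW(h_t)\varphi-W(h_t)U\varphi=W(h_t)\big(e^{2i\operatorname{Re}\langle f(x),h_t\rangle}-1\big)U\varphi\to0 .$$
This transfers parts 1–3 from $UHU^*$ to $H$. Part 4 transfers by (A3), because $\|f(x)\|\le C|x|$ implies
$$\|N^{1/2}U^*\eta\|\le\|N^{1/2}\eta\|+C\||x|\eta\|.\qquad\square$$

The rest of the paper proves Theorem 2. Complex conjugation on $\mathcal K$ and $\mathfrak g$ preserves the hypotheses and reverses time, so we treat only $t\to+\infty$. Throughout, $E<\Sigma$, and constants may depend on $E$.

## 3. The field equation

For $\psi\in\mathcal H_E$ and $v=\min(\langle x\rangle^k,\Lambda)$, the localization formula reads
$$q(v\psi,v\psi)=\operatorname{Re}\langle v^2\psi,H\psi\rangle+\||\nabla v|\psi\|^2 .$$
Letting $\Lambda\to\infty$ and using (A3), we obtain
$$\|\langle x\rangle^k\psi\|_Q+\|\langle x\rangle^k\pi_l\psi\|\le C_k\|\psi\|,\qquad\psi\in\mathcal H_E. \tag{3.1}$$

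We write $\langle h|$ for a partial inner product. For $\psi\in D(H_f^{1/2})$, let $\mathbf a\psi$ be the $\mathfrak g\otimes\mathcal H$-valued function of $\omega$ with $a(h)\psi=\langle h|\mathbf a\psi$. Then
$$\|\omega^{1/2}\mathbf a\psi\|=\|H_f^{1/2}\psi\|,\qquad \|\mathbf a\psi\|=\|N^{1/2}\psi\|\le\infty.$$
Define the *current*, a bounded map $J:Q\to\mathfrak h\otimes\mathcal H$, by
$$J\psi=\sum_{l\le m}\big(2G_l\,\pi_l\psi-i(\partial_lG_l)\psi\big)+\sum_{l>m}G_l\,M_l\psi .$$
For $h\in\mathfrak h_0:=C_c^\infty((0,\infty);\mathfrak g)$, put $c_l(x)=2\operatorname{Re}\langle h,G_l(x)\rangle$ and
$$I(h)=\sum_{l\le m}\big(2c_l\pi_l-i(\partial_lc_l)+c_l^2\big)+\sum_{l>m}c_lM_l. \tag{3.2}$$

**Lemma 3.** *For $\psi\in Q$, $h\in\mathfrak h_0$ and $t\in\mathbb R$,*
$$e^{itH}W(h_t)\psi_t=W(h)\psi+i\int_0^te^{i\tau H}W(h_\tau)I(h_\tau)\psi_\tau\,d\tau, \tag{3.3}$$
$$\mathbf a\psi_t=e^{-it(H+\omega)}\mathbf a\psi+F_t,\qquad F_t:=-i\int_0^te^{-iu(H+\omega)}J\psi_{t-u}\,du. \tag{3.4}$$

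*Proof.* The operator $W=W(h)$ preserves $Q$, and $W^*\phi(G_l)W=\phi(G_l)+c_l$. Hence, on $Q$,
$$w(\eta,W\psi)-w(W^*\eta,\psi)=\langle\eta,WI(h)\psi\rangle .$$
By (A2), for $\psi\in D(H)$ the function $e^{itH_f}\psi_t$ is $C^1$, with
$$\frac d{dt}e^{itH_f}\psi_t=-ie^{itH_f}(H-H_f)\psi_t. \tag{3.5}$$
For $\eta,\psi\in D(H)$, the derivative of
$$\langle\eta_t,W(h_t)\psi_t\rangle=\langle e^{itH_f}\eta_t,W(h)e^{itH_f}\psi_t\rangle$$
is therefore $i\langle\eta_t,W(h_t)I(h_t)\psi_t\rangle$. This proves (3.3), which extends to $\psi\in Q$ by continuity.

Now replace $h$ by $zh$ and apply $\partial_{\bar z}$ at $z=0$. The result is
$$e^{itH}a(h_t)\psi_t=a(h)\psi-i\int_0^te^{i\tau H}\langle h_\tau|J\psi_\tau\,d\tau .$$
Replacing $h$ by $h_{-t}$ gives (3.4). $\square$

Put $\mathcal D_E=\mathcal H_E\cap D(N^{1/2})$. By (3.4), this space is invariant under the dynamics.

**Lemma 4.** *For $\chi\in C_c^\infty(\mathbb R)$, the operators $\chi(H)$ and $\chi(H)\pi_l$ extend to bounded operators on $D(N^{1/2})$. In particular, the closure of $\mathcal D_E$ contains $\mathcal H_{E'}$ for all $E'<E$.*

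*Proof.* By (3.4), $\|N^{1/2}\eta_t\|\le\|N^{1/2}\eta\|+C|t|\|\eta\|_Q$. Fourier inversion shows that $\chi(H)(H-i)$ maps $Q\cap D(N^{1/2})$ boundedly into $D(N^{1/2})$.

The Laplace transform of (3.4) is
$$\mathbf a(H-i)^{-1}\eta=(H+\omega-i)^{-1}\big(\mathbf a\eta-J(H-i)^{-1}\eta\big).$$
This identity extends by closure to all $\eta\in D(N^{1/2})$. It shows that $(H-i)^{-1}$ maps $D(N^{1/2})$ boundedly into $Q\cap D(N^{1/2})$.

The same is true of $(H-i)^{-1}\pi_l$. To see this, apply the identity to $\pi_l\eta$, where $\eta$ is a finite-particle vector built from $C_c^\infty(\mathbb R^m)$ and $\mathfrak h_0$. We have $\mathbf a\pi_l\eta=\pi_l\mathbf a\eta+G_l\eta$. The operator $(H+\omega-i)^{-1}\pi_l$ is bounded, and so is $(H-i)^{-1}\pi_l:\mathcal H\to Q$.

Composing these maps proves the first claim. For the second, apply $\mathsf P\chi(H)$ to $D(N^{1/2})$. $\square$

## 4. Radiation on the line

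Let $\mathfrak h^e=L^2(\mathbb R,ds;\mathfrak g)$. We embed $\mathfrak h$ in $\mathfrak h^e$ as the positive-frequency functions,
$$h(s)=(2\pi)^{-1/2}\int_0^\infty e^{i\omega s}h(\omega)\,d\omega .$$
Then $\mathcal H\subset\mathcal H^e:=\mathcal K\otimes\Gamma(\mathfrak h^e)$. We extend $\omega$ as $-i\partial_s$ and $H_f$ as $d\Gamma(-i\partial_s)$, so that $h_t(s)=h(s-t)$. The operators $N$, $\mathbf a$, $\phi$ and $W$ have their usual meaning on $\mathcal H^e$. The symbols $1_{<r}$ and $1_{>r}$ denote cutoffs in $s$.

For $G$ as in (A1),
$$\|\partial_s^jG(x,s)\|_{\mathfrak g}\le C\langle x\rangle^n\langle s\rangle^{-1-\mu-j},\qquad j=0,1. \tag{4.1}$$
Indeed, three integrations by parts bound the contribution of a smooth dyadic piece $\omega\sim\lambda$ by
$$C\langle x\rangle^n\lambda^{1+\mu+j}\langle\lambda\rangle^{-4}(1+\lambda|s|)^{-3}.$$
Summing over $\lambda\in2^{\mathbb Z}$ gives (4.1).

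For a unit vector $\psi\in\mathcal H_E$, (3.1) and (4.1) give
$$\|(J\psi_t)(s)\|\le C\langle s\rangle^{-1-\mu},\qquad\int_{\mathbb R}(J\psi_t)(s)\,ds=0. \tag{4.2}$$
The integral vanishes because the Fourier transform of $J\psi_t$ is continuous and is zero for $\omega<0$. In this representation,
$$F_t(s)=-i\int_0^te^{-iuH}(J\psi_{t-u})(s-u)\,du. \tag{4.3}$$

**Lemma 5.** *The following hold uniformly over unit vectors $\psi\in\mathcal H_E$.*

**(a)** *For all real $t$ and $s$, $\|F_t(s)\|\le C$ and $\|F_t\|\le C|t|^{1/2}$. For $t\ge0\ge s$, $\|F_t(s)\|\le C\langle s\rangle^{-\mu}$.*

**(b)** *If $b$ is a norm-integrable function whose values are bounded operators from $\mathfrak g\otimes\mathcal H$ to a Hilbert space, then*
$$\Big\|\int b(s)F_t(s)\,ds\Big\|\le C\int\langle s\rangle^{-1-\mu}\,\|b(\cdot+s)-b\|_{L^1}\,ds .$$

**(c)** *Put $m_T(s)=\frac1T\int_0^T\|F_t(s)\|^2dt$. Then $\limsup_{T\to\infty}m_T(s)\le C\langle s\rangle^{-2\mu}$ for every $s$.*

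**(d)** *For $r,\varepsilon>0$ there is a finite-rank orthogonal projection $\Pi\le1_{[-r,r]}$ on $\mathfrak h^e$, independent of $\psi$, such that $\|(1_{[-r,r]}-\Pi)F_t\|\le\varepsilon$ for all $t\ge0$.*

*Proof.* (a) The pointwise bounds follow from (4.2) and (4.3). So does $\|F_t\|_{L^1}\le C|t|$. Together they give the $L^2$ bound.

(b) By the vanishing integral in (4.2),
$$\int b(s)F_t(s)\,ds=-i\int_0^tdu\int ds\,\big[b(s+u)-b(u)\big]e^{-iuH}(J\psi_{t-u})(s).$$
Take norms and integrate over $u$ first.

(c) By (a), we may assume $s\ge0$. Let $F_t^\ell(s)=\ell^{-1}\int_0^\ell F_t(s+\tau)\,d\tau$. Part (b) gives $\|F_t^\ell(s)\|\le C\ell^{-\mu}$ for $\ell\ge1$.

For $\omega>0$ we have $|1-\ell^{-1}\int_0^\ell e^{i\omega\tau}d\tau|^2\le\ell\omega$. Hence (3.4) gives
$$\|F_t-F_t^\ell\|^2\le\ell\,\|\omega^{1/2}F_t\|^2\le\ell\big(\|H_f^{1/2}\psi_t\|+\|H_f^{1/2}\psi\|\big)^2\le C\ell .$$
Therefore, for all $t$, $s$ and $\Lambda>0$,
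$$\frac1\Lambda\int_0^\Lambda\|F_t(s+\tau)\|^2d\tau\le C\big(\ell/\Lambda+\ell^{-2\mu}\big). \tag{4.4}$$

For $s,t,\tau\ge0$, (4.2) and (4.3) also give
$$\|F_{t+\tau}(s+\tau)-e^{-i\tau H}F_t(s)\|\le C\langle s\rangle^{-\mu},$$
and hence
$$\|F_t(s)\|^2\le2\|F_{t+\tau}(s+\tau)\|^2+C\langle s\rangle^{-2\mu}.$$
Average this over $t\in[0,T]$ and $\tau\in[0,\Lambda]$. By (a), replacing the time $t+\tau$ by $t$ costs at most $C\Lambda/T$. Then (4.4) yields
$$m_T(s)\le C\big(\Lambda/T+\ell/\Lambda+\ell^{-2\mu}+\langle s\rangle^{-2\mu}\big).$$
Let $T$, then $\Lambda$, then $\ell$ tend to infinity.

(d) By (3.1), $J\psi$ is a finite sum of terms $g(x)\xi$, where $\|\xi\|\le C$ and $g$ is $\langle x\rangle^{-1}G_l$ or $\langle x\rangle^{-1}\partial_lG_l$. Each $g$ is continuous and vanishes at infinity, so its range is precompact in $\mathfrak h$.

Choose finite-rank projections $\Pi_k\uparrow1_{[-r,r]}$. Strong convergence is uniform on compact sets, so for each $u$,
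$$\delta_k(u):=\sup_{\psi\in\mathcal H_E,\ \|\psi\|=1}\|(1_{[-r,r]}-\Pi_k)e^{-iu\omega}J\psi\|\to0 .$$
By (4.2), $\delta_k(u)\le C_r\langle u\rangle^{-1-\mu}$. Dominated convergence gives
$$\|(1_{[-r,r]}-\Pi_k)F_t\|\le\int_0^\infty\delta_k(u)\,du\to0.\qquad\square$$

The next lemma says that distant radiation couples weakly to the particles, however much of it there is.

**Lemma 6.** *Let $\psi\in\mathcal D_E$ be a unit vector. Let $t\ge0$, $v\in\mathbb R$, $r\ge1$, and let $S$ be a contraction on $\mathcal H^e$. Suppose that $\xi\in D(N^{1/2})\subset\mathcal H^e$ satisfies $\|\xi\|\le1$ and*
$$(\mathbf a\xi)(s)=S\,(\mathbf a\psi_t)(s-v)\quad\text{for a.e. }s>r .$$
*Then*
$$\|\langle x\rangle^{-n}\phi(1_{>r}G_l)\xi\|\le C\big(1+\|N^{1/2}\psi\|\big)\,r^{-1/2-\mu}.$$
*If $h\in\mathfrak h^e$ is a Schwartz function, the same bound holds for $\|a(1_{>r}h)\xi\|$, with $C$ depending on $h$.*

*Proof.* Put $b(s)=1_{>r}(s)\,\langle x\rangle^{-n}\langle G_l(x,s)|\,S$. By (4.1),
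$$\|b\|_{L^2}\le Cr^{-1/2-\mu},\qquad \|b\|_{L^1}\le Cr^{-\mu},$$
and the total variation of $b$ is at most $Cr^{-1-\mu}$. Hence
$$\|b(\cdot+s)-b\|_{L^1}\le Cr^{-1-\mu}\min(|s|,r).$$

By (3.4),
$$\langle x\rangle^{-n}a(1_{>r}G_l)\xi=\int b(s+v)\big[e^{-itH}(\mathbf a\psi)(s-t)+F_t(s)\big]ds .$$
The first term has norm at most $\|b\|_{L^2}\|N^{1/2}\psi\|$. By Lemma 5(b), the second has norm at most $Cr^{-2\mu}\le Cr^{-1/2-\mu}$. The same calculation applies to $h$.

For the creation part, apply $\|a^*(g)\eta\|^2=\|a(g)\eta\|^2+\|g\|^2\|\eta\|^2$ at each $x$. $\square$

## 5. Bound states and wave operators

**Lemma 7.** *Let $\rho_k$ be density matrices on $\mathcal H^e$ such that*
$$\sup_k\operatorname{Tr}\rho_k(p^2+x^2+N)<\infty,\qquad\inf_\Pi\limsup_k\operatorname{Tr}\rho_k\,d\Gamma(1-\Pi)=0,$$
*where $\Pi$ runs over finite-rank orthogonal projections on $\mathfrak h^e$. Then a subsequence converges in trace norm.*

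*Proof.* The projection $P=1_{\{p^2+x^2\le\Lambda\}}\otimes\Gamma(\Pi)1_{\{N\le\Lambda\}}$ has finite rank, and
$$1-P\le\Lambda^{-1}(p^2+x^2+N)+d\Gamma(1-\Pi).$$
Since $\|\rho_k-P\rho_kP\|_1\le2(\operatorname{Tr}\rho_k(1-P))^{1/2}$, the sequence is totally bounded. $\square$

**Proof of part 1.** Let $\varphi\in\mathcal H_E$ be a unit eigenvector with eigenvalue $\lambda$, and form $F_t$ with $\psi=\varphi$. As $t\to\infty$, the function $e^{it\lambda}F_t(s)$ converges pointwise and boundedly to
$$F_\infty(s)=-i\int_0^\infty e^{-iu(H-\lambda)}(J\varphi)(s-u)\,du .$$
By Lemma 5(c), $\|F_\infty(s)\|\le C\langle s\rangle^{-\mu}$. This bound is square integrable.

Test (3.4) against any $h\in\mathfrak h^e$ whose Fourier transform lies in $C_c^\infty(\mathbb R\setminus\{0\};\mathfrak g)$. The Riemann–Lebesgue lemma gives $a(h_{-t})\varphi\to0$, so $a(h)\varphi=\langle h|F_\infty$. Hence $\mathbf a\varphi=F_\infty$, and
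$$\varphi\in\mathcal D_E,\qquad\|(\mathbf a\varphi)(s)\|\le C\langle s\rangle^{-\mu}. \tag{5.1}$$

With $\Pi$ from Lemma 5(d), we get $\|(1-\Pi)\mathbf a\varphi\|^2\le\varepsilon^2+Cr^{1-2\mu}$, uniformly in $\varphi$. By (3.1) and Lemma 7, there is no infinite orthonormal sequence of such eigenvectors. $\square$

**Proof of part 2.** A function $h\in\mathfrak h_0$ is Schwartz in $s$. So (4.1) gives
$$|\langle h_\tau,G_l(x)\rangle|+|\langle h_\tau,\nabla G_l(x)\rangle|\le C_h\langle x\rangle^n\langle\tau\rangle^{-1-\mu}. \tag{5.2}$$
By (3.1), $\|I(h_\tau)\varphi\|$ is integrable in $\tau$. The limit therefore exists by (3.3).

The limit extends to all $h\in\mathfrak h$ by (5.1) and the standard bound
$$\|(W(h_t)-W(h_t'))\varphi\|\le C(1+\|h\|)\,\|h-h'\|\,\|(N+1)^{1/2}\varphi\| .$$

Since $h_t,h_t'\rightharpoonup0$, testing on coherent vectors shows that $W(h_t)^*W(h_t')$ converges weakly to the scalar $\langle W(h)\Omega,W(h')\Omega\rangle$. Thus $\Omega_+$ preserves inner products on a total set, and it extends to an isometry into $\mathsf P\mathcal H$. Shifting $t$ in the limit gives the intertwining relation. $\square$

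## 6. Emitted radiation does not return

For each $r$, factorize
$$\mathcal H^e=\mathcal L_r\otimes\mathcal F_r,\qquad\mathcal L_r=\mathcal K\otimes\Gamma(1_{<r}\mathfrak h^e),\quad\mathcal F_r=\Gamma(1_{>r}\mathfrak h^e).$$
For $\varphi\in\mathcal H^e$, define $\varphi^r\in\mathcal L_r$ by $\Gamma(1_{<r})\varphi=\varphi^r\otimes\Omega$, and put
$$\Theta_r(\varphi)=|\varphi^r\rangle\langle\varphi^r|\otimes1_{\mathcal F_r}.$$
This observable places no condition on the photons beyond $r$. Its norm is at most $\|\varphi\|^2$. Since $\Gamma(1_{<r})\to1$ strongly,
$$\Theta_r(\varphi)\to|\varphi\rangle\langle\varphi|\quad\text{weakly as }r\to\infty. \tag{6.1}$$

**Proposition 8.** *Let $\varphi,\psi\in\mathcal D_E$ be unit vectors. There is $C=C(\varphi,\psi)$ such that for all $t,u\ge0$ and $R\ge1$,*
$$\langle\psi_t,\Theta_R(\varphi)\psi_t\rangle\le\langle\psi_{t+u},\Theta_{R+u}(\varphi_u)\psi_{t+u}\rangle+CR^{1/2-\mu}. \tag{6.2}$$
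*If $\varphi$ is an eigenvector, then also*
$$\langle\psi_t,\Theta_R(\varphi)\psi_t\rangle\le\big\|\langle\varphi|\Omega_+^*\psi\big\|_{\mathcal F}^2+CR^{1/2-\mu}. \tag{6.3}$$

*Proof.* **Step 1: domains.** Formula (2.1) defines a bounded form on
$$Q_N=D(|p|)\cap D(V_+^{1/2})\cap D(N^{1/2})\subset\mathcal H^e.$$
We claim that
$$w(\xi,\eta)=\langle\xi,(H-H_f)\eta\rangle\qquad(\xi\in Q_N,\ \eta\in\mathcal D_E). \tag{6.4}$$
The projection onto $\mathcal H$ preserves $Q_N$. It commutes with all operators in (2.1), because $G_l(x)\in\mathfrak h$. So we may assume $\xi\in\mathcal H$. Then $1_{\{H_f\le k\}}\xi$ lies in $Q$, where the identity holds, and it converges to $\xi$ in $Q_N$. This proves (6.4).

**Step 2: a comparison state.** Fix $t$ and $R$, and put
$$\Phi=\langle\varphi^R|\psi_t\in\mathcal F_R .$$
Then $\Phi\in D(N^{1/2})$, and $\|\Phi\|^2$ is the left side of (6.2).

Let $r=R+u$ and $\Phi_u=e^{-iuH_f}\Phi\in\mathcal F_r$. On $\mathcal L_r\otimes\mathcal F_r$, define the contraction
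$$Y_u=1\otimes|\Phi_u\rangle\langle\Omega| .$$
Both $Y_u$ and $Y_u^*$ preserve $Q_N$. Because the cut moves with the free photons, $Y_u=e^{-iuH_f}Y_0e^{iuH_f}$. Set
$$z(u)=\langle Y_u\varphi_u,\psi_{t+u}\rangle=\langle(\varphi_u)^r\otimes\Phi_u,\psi_{t+u}\rangle .$$
Then $z(0)=\|\Phi\|^2$. By (3.5) and (6.4), $z$ is $C^1$, and
$$-iz'(u)=w(\varphi_u,Y_u^*\psi_{t+u})-w(Y_u\varphi_u,\psi_{t+u}).$$

Put $B_l=\phi(1_{>r}G_l)$. The operators $Y_u$ and $Y_u^*$ commute with all particle operators and with $\phi(1_{<r}G_l)$. Therefore
$$
\begin{aligned}
-iz'(u)={}&\sum_{l\le m}\Big(\langle\pi_l\varphi_u,[B_l,Y_u^*]\psi_{t+u}\rangle-\langle[B_l,Y_u]\varphi_u,\pi_l\psi_{t+u}\rangle\Big)\\
&+\sum_{l>m}\langle M_l\varphi_u,[B_l,Y_u^*]\psi_{t+u}\rangle .
\end{aligned}
$$

**Step 3: the derivative is integrable.** Insert $\langle x\rangle^n\langle x\rangle^{-n}$ in each inner product and use (3.1). It remains to bound $\|\langle x\rangle^{-n}B_l\xi\|$ for four vectors $\xi$. Lemma 6 applies to each.

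- For $\xi=\psi_{t+u}$ and $\xi=\varphi_u$, use the respective orbit, with $S=1$ and $v=0$.
- The vector $\xi=Y_u^*\psi_{t+u}$ has no photons beyond $r$, so take $S=0$.
- For $\xi=Y_u\varphi_u$, we have $\xi=S_0e^{-iuH_f}\psi_t$, where
$$S_0=|(\varphi_u)^r\rangle\langle e^{-iuH_f}\varphi^R|\otimes1$$
is a contraction acting only on $\mathcal L_r$. Thus $(\mathbf a\xi)(s)=S_0e^{-iuH_f}(\mathbf a\psi_t)(s-u)$ for $s>r$. Take $S=S_0e^{-iuH_f}$ and $v=u$.

It follows that $|z'(u)|\le C(R+u)^{-1/2-\mu}$, with $C$ independent of $t$ and $R$. Since $\mu>\frac12$,
$$\|\Phi\|^2\le|z(u)|+CR^{1/2-\mu}\qquad\text{for all }u\ge0. \tag{6.5}$$
Moreover,
$$|z(u)|\le\tfrac12\|\Phi\|^2+\tfrac12\langle\psi_{t+u},\Theta_r(\varphi_u)\psi_{t+u}\rangle.$$
These two inequalities prove (6.2).

**Step 4: the limit $u\to\infty$.** Let $\varphi$ be an eigenvector. We claim that for every $\Xi\in\mathcal F_R\subset\Gamma(\mathfrak h^e)$,
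$$\lim_{u\to\infty}\langle(\varphi_u)^{R+u}\otimes e^{-iuH_f}\Xi,\psi_{t+u}\rangle=\langle\varphi\otimes\Xi,\Omega_+^*\psi_t\rangle. \tag{6.6}$$
All these expressions are bounded by $\|\Xi\|$. So it suffices to take $\Xi=W(g)\Omega$, with $g$ supported in $s>R$. The first vector on the left is then
$$W(g_u)\Gamma(1_{<R+u})\varphi_u=W(g_u)\varphi_u+o(1),$$
because $\varphi_u$ is a phase times $\varphi$.

Write $g=h+h'$, with $h\in\mathfrak h$ and $h'\perp\mathfrak h$. The projection of $W(g_u)\varphi_u$ onto $\mathcal H$ is $e^{-\|h'\|^2/2}W(h_u)\varphi_u$. The projection of $\Xi$ onto $\mathcal F$ is $e^{-\|h'\|^2/2}W(h)\Omega$. So (6.6) follows from the definition of $\Omega_+$.

Now take $\Xi=\Phi$. By intertwining, $\|\langle\varphi|\Omega_+^*\psi_t\|$ does not depend on $t$. Hence
$$\lim_{u\to\infty}|z(u)|\le\tfrac12\|\Phi\|^2+\tfrac12\|\langle\varphi|\Omega_+^*\psi\|^2.$$
Together with (6.5), this proves (6.3). $\square$

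## 7. The time-averaged state

**Proposition 9.** *Let $\psi\in\mathcal D_E$ be a unit vector. There are times $T_k\to\infty$ and a density matrix $\rho$ on $\mathcal H^e$ such that*
$$\operatorname{Tr}\rho X=\lim_{k\to\infty}\frac1{T_k}\int_0^{T_k}\langle\psi_t,X\psi_t\rangle\,dt \tag{7.1}$$
*for every $r$ and every bounded $X$ acting only on $\mathcal L_r$. Moreover, $\rho$ is supported in $\mathsf P\mathcal H$, and $\operatorname{Tr}\rho H\le E$.*

*Proof.* **Existence.** By Lemma 5(a), Lemma 5(c) and dominated convergence, there are a constant $C_0$ and times $T_k\ge k$ with
$$\int_{-\infty}^k\big(m_{T_k}(s)-C_0\langle s\rangle^{-2\mu}\big)_+ds+\frac1{T_k}\int_0^{T_k}\|1_{<k-t}\,\mathbf a\psi\|^2dt\le\frac1k .$$
Define
$$\bar\rho_k=\frac1{T_k}\int_0^{T_k}|\psi_t\rangle\langle\psi_t|\,dt,\qquad\rho_k=(\operatorname{Tr}_{\mathcal F_k}\bar\rho_k)\otimes|\Omega\rangle\langle\Omega| .$$
Thus $\rho_k$ is the time average with the photons beyond $s=k$ removed.

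By (3.4) and the choice of $T_k$,
$$\operatorname{Tr}\rho_kN=\frac1{T_k}\int_0^{T_k}\|1_{<k}\,\mathbf a\psi_t\|^2dt\le\frac2k+2C_0\int\langle s\rangle^{-2\mu}ds\le C .$$
Similarly, with $\Pi$ from Lemma 5(d) and $k>r$,
$$\operatorname{Tr}\rho_k\,d\Gamma(1-\Pi)\le 2/k+2\varepsilon^2+Cr^{1-2\mu}.$$
By (3.1), $\operatorname{Tr}\rho_k(p^2+x^2+V_+)\le C$.

Lemma 7 now gives a subsequence along which $\rho_k\to\rho$ in trace norm. All limits below are taken along it. Since $\rho_k$ and $\bar\rho_k$ agree on $\mathcal L_k$, (7.1) follows. In particular, $\operatorname{Tr}\rho\mathsf P=1$.

**Unbounded observables.** Regard
$$\xi_k=\rho_k^{1/2},\qquad \zeta_k=\bar\rho_k^{\,1/2},\qquad \xi=\rho^{1/2}$$
as vectors in the Hilbert–Schmidt space $\mathcal H^e\otimes\overline{\mathcal H^e}$. Operators act on the first factor. The Powers–Størmer inequality $\|\xi_k-\xi\|^2\le\|\rho_k-\rho\|_1$ gives $\xi_k\to\xi$. The sequence is bounded in $Q_N\otimes\overline{\mathcal H^e}$, so it also converges weakly in that space.

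Let $X$ be one of
$$1_{\{|x|\le\Lambda\}}\pi_l,\qquad1_{\{|x|\le\Lambda\}}M_l\phi(G_l),\qquad a(h)\quad(h\in\mathfrak h^e\text{ Schwartz}).$$
Each is bounded from $Q_N$ to $\mathcal H^e$. Obtain $X_k$ from $X$ by replacing $G_l$ with $1_{<k}G_l$, or $h$ with $1_{<k}h$.

Lemma 6 gives $\|(X-X_k)\zeta_k\|\to0$. Also $\|(X-X_k)\xi_k\|\to0$, by (4.1) and because $\xi_k$ has no photons beyond $k$. Finally, $X_k$ acts only on $\mathcal L_k$, where $\xi_k$ and $\zeta_k$ have the same reduced state. Consequently,
$$\|X\xi\|\le\liminf_k\|X\zeta_k\|,\qquad\langle\xi,X\xi\rangle=\lim_k\langle\zeta_k,X\zeta_k\rangle. \tag{7.2}$$

For Schwartz $h\perp\mathfrak h$, this gives $a(h)\xi=0$. Such $h$ are dense in $\mathfrak h^\perp$, so $\rho$ is supported in $\mathcal H$.

**Energy.** We compare $q(\xi,\xi)$ with $q(\zeta_k,\zeta_k)=\langle\psi,H\psi\rangle$, term by term.

- *Kinetic terms.* Letting $\Lambda\to\infty$ in (7.2) gives $\|\pi_l\xi\|\le\liminf\|\pi_l\zeta_k\|$.
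- *Linear terms.* Their expectations converge. Indeed, by (3.1) the region $|x|>\Lambda$ contributes $O(\Lambda^{-1})$ to the expectation in $\zeta_k$, uniformly in $k$.
- *Field energy.* Choose an orthonormal basis $(e_i)\subset\mathfrak h_0$ of $\mathfrak h$ whose span is a core for $\omega^{1/2}$. Then $\|H_f^{1/2}\xi\|^2=\sum_i\|a(\omega^{1/2}e_i)\xi\|^2$. By (7.2) and Fatou's lemma, this is at most $\liminf\|H_f^{1/2}\zeta_k\|^2$.
- *Potential terms.* The expectations of $K$ and $V_\pm$ are the same in $\xi_k$ and $\zeta_k$. That of $K$ converges, and that of $V_+$ is weakly lower semicontinuous. That of $V_-$ converges because, for every $\delta>0$,
$$\|V_-^{1/2}(\xi_k-\xi)\|^2\le\delta\||p|(\xi_k-\xi)\|^2+C_\delta\|\xi_k-\xi\|^2 .$$

Adding these gives $\operatorname{Tr}\rho H=q(\xi,\xi)\le\langle\psi,H\psi\rangle\le E$. $\square$

## 8. Proof of asymptotic completeness

Let $\psi\in\mathcal D_E$ be a unit vector, and take $\rho$ from Proposition 9.

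**Below $\Sigma$, the state $\rho$ is carried by bound states.** Let $\varphi\in\mathcal D_{E'}$ be a unit vector, where $E\le E'<\Sigma$, and fix $u\ge0$. Average (6.2) over $t\in[0,T_k]$ and let $k\to\infty$. The time shift by $u$ does not affect the limit, so
$$\operatorname{Tr}\rho\,\Theta_R(\varphi)\le\operatorname{Tr}\rho\,\Theta_{R+u}(\varphi_u)+CR^{1/2-\mu}.$$
Letting $R\to\infty$ and using (6.1), we obtain
$$\langle\varphi,\rho\varphi\rangle\le\langle\varphi_u,\rho\varphi_u\rangle\qquad(u\ge0). \tag{8.1}$$
By Lemma 4, this extends to all $\varphi\in\mathcal H_*$.

If $\varphi\in\mathcal H_*\ominus\mathcal H_b$, its spectral measure is continuous. Since $\rho$ is trace class, Wiener's theorem shows that the Cesàro mean in $u$ of the right side of (8.1) tends to zero. Hence $\rho\varphi=0$. With $P_b$ and $P_*$ the projections onto $\mathcal H_b$ and $\mathcal H_*$, this gives
$$\operatorname{Tr}\rho P_b=\operatorname{Tr}\rho P_* .$$

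**The bound states carry a definite weight.** Fix $E'\in(E,\Sigma)$ and let $E_0=\inf\sigma(H)$. Apply Markov's inequality to $H-E_0\ge0$. Since $\rho$ is supported in $\mathsf P\mathcal H$ and $\operatorname{Tr}\rho H\le E$,
$$\operatorname{Tr}\rho P_b=\operatorname{Tr}\rho P_*\ge1-\frac{E-E_0}{E'-E_0}=:c_E>0. \tag{8.2}$$
The constant $c_E$ does not depend on $\psi$.

**This weight lies in the range of $\Omega_+$.** Let $(\varphi_i)$ be an orthonormal eigenbasis of $\mathcal H_b$. By (5.1), Proposition 8 applies to each $\varphi_i$, with a larger $E<\Sigma$ if necessary. Average (6.3) over $t\in[0,T_k]$, let $k\to\infty$, and then let $R\to\infty$. This gives
$$\langle\varphi_i,\rho\varphi_i\rangle\le\|\langle\varphi_i|\Omega_+^*\psi\|^2.$$
Summing over $i$ and using (8.2), we conclude that
$$\|\Omega_+^*\psi\|^2\ge c_E\|\psi\|^2\qquad\text{for all }\psi\in\mathcal D_E. \tag{8.3}$$
By Lemma 4, (8.3) extends to $\mathcal H_{E''}$ for every $E''<E$.

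**Conclusion.** Let $\eta\perp\operatorname{Ran}\Omega_+$. The range of $\Omega_+$ reduces $H$ and lies in $\mathsf P\mathcal H$. So $\mathsf P1_{(-\infty,E'']}(H)\eta$ is also orthogonal to that range. By (8.3), this vector is zero.

Since $E''<E<\Sigma$ were arbitrary, $\eta\perp\mathcal H_*$. The range of an isometry is closed, so $\mathcal H_*\subset\operatorname{Ran}\Omega_+$. This proves part 3. $\square$

## 9. Proof of the photon bound

Write $\|\eta\|_N=\|(N+1)^{1/2}\eta\|$. By (3.4) and Lemma 5(a),
$$\|\eta_t\|_N\le C\langle t\rangle^{1/2}\|\eta\|_N\qquad(\eta\in\mathcal D_E,\ t\in\mathbb R). \tag{9.1}$$

Let $\varphi\in\mathcal H_b$ be an eigenvector. We first show that $\|\langle x\rangle^n\varphi\|_N<\infty$. For $\delta\le1$, split $\mathbf a\varphi$ at $|s|=1/\delta$. By (5.1),
$$\|1_{\{\omega<\delta\}}\mathbf a\varphi\|\le\delta^{1/2}\|1_{\{|s|\le1/\delta\}}\mathbf a\varphi\|_{L^1}+\|1_{\{|s|>1/\delta\}}\mathbf a\varphi\|\le C\delta^{\mu-1/2}.$$
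On $\mathcal H$ we have $N\le d\Gamma(1_{\{\omega<\delta\}})+H_f/\delta$. Hence, by (3.1),
$$\|N^{1/2}1_{\{|x|>\Lambda\}}\varphi\|\le C\delta^{\mu-1/2}+C_k\delta^{-1/2}\Lambda^{-k}.$$
Taking $\delta=\Lambda^{-k}$ shows that the left side decays faster than any power of $\Lambda$. This proves the claim.

Now let $h\in\mathfrak h_0$ and $\chi\in C_c^\infty((-\infty,\Sigma))$, and put
$$\psi=\chi(H)\,\Omega_+(\varphi\otimes W(h)\Omega).$$
By part 3, such vectors span a dense subspace of $\mathcal H_*$. By (3.3),
$$\psi_t=\chi(H)W(h_t)\varphi_t+i\int_t^\infty e^{i(\tau-t)H}\,\mathsf P\chi(H)W(h_\tau)I(h_\tau)\varphi_\tau\,d\tau. \tag{9.2}$$

From (3.2) and $W(h)\pi_l=(\pi_l-c_l)W(h)$, we get
$$W(h)I(h)=\Big[\sum_{l\le m}\big(2\pi_lc_l+i(\partial_lc_l)-c_l^2\big)+\sum_{l>m}c_lM_l\Big]W(h).$$
The operators $W(h_\tau)$ commute with functions of $x$ and are uniformly bounded on $D(N^{1/2})$. So Lemma 4, (5.2) and the claim above give
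$$\|\mathsf P\chi(H)W(h_\tau)I(h_\tau)\varphi_\tau\|_N\le C\langle\tau\rangle^{-1-\mu}.$$
Inserting this and (9.1) into (9.2), we obtain for all $t\ge0$
$$\|\psi_t\|_N\le C+C\int_0^\infty\langle\tau\rangle^{1/2}\langle\tau\rangle^{-1-\mu}\,d\tau<\infty .$$
This proves part 4 and completes the proofs of Theorems 2 and 1. $\square$

## References

- **[Ar]** A. Arai, *Rigorous theory of spectra and radiation for a model in quantum electrodynamics*, J. Math. Phys. 24 (1983).
- **[BFSS]** V. Bach, J. Fröhlich, I. M. Sigal, A. Soffer, *Positive commutators and the spectrum of Pauli–Fierz Hamiltonian of atoms and molecules*, Commun. Math. Phys. 207 (1999).
- **[DG]** J. Dereziński, C. Gérard, *Asymptotic completeness in quantum field theory. Massive Pauli–Fierz Hamiltonians*, Rev. Math. Phys. 11 (1999).
- **[DGK]** W. De Roeck, M. Griesemer, A. Kupiainen, *Asymptotic completeness for the massless spin-boson model*, Adv. Math. 268 (2015); arXiv:1301.2357.
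- **[DJ]** J. Dereziński, V. Jakšić, *Spectral theory of Pauli–Fierz operators*, J. Funct. Anal. 180 (2001).
- **[DK]** W. De Roeck, A. Kupiainen, *Approach to ground state and time-independent photon bound for massless spin-boson models*, Ann. Henri Poincaré 14 (2013); arXiv:1109.5582.
- **[FGS]** J. Fröhlich, M. Griesemer, B. Schlein, *Asymptotic completeness for Rayleigh scattering*, Ann. Henri Poincaré 3 (2002); arXiv:math-ph/0103048.
- **[FGSi]** J. Fröhlich, M. Griesemer, I. M. Sigal, *Spectral theory for the standard model of non-relativistic QED*, Commun. Math. Phys. 283 (2008); see also arXiv:0904.1014.
- **[FS]** J. Faupin, I. M. Sigal, *On Rayleigh scattering in non-relativistic quantum electrodynamics*, Commun. Math. Phys. 328 (2014); see also arXiv:1202.6151 and arXiv:1211.0268.
- **[Ge]** C. Gérard, *On the scattering theory of massless Nelson models*, Rev. Math. Phys. 14 (2002).
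- **[GGM]** V. Georgescu, C. Gérard, J. S. Møller, *Spectral theory of massless Pauli–Fierz models*, Commun. Math. Phys. 249 (2004).
- **[GK]** M. Griesemer (joint work with V. Kußmaul), *On Rayleigh scattering in the massless Nelson model*, conference abstract, Local Quantum Physics 52, Paderborn, 8 May 2026.
- **[Go]** S. Golénia, *Positive commutators, Fermi golden rule and the spectrum of zero temperature Pauli–Fierz Hamiltonians*, J. Funct. Anal. 256 (2009).
- **[Gr]** M. Griesemer, *Exponential decay and ionization thresholds in non-relativistic quantum electrodynamics*, J. Funct. Anal. 210 (2004); arXiv:math-ph/0206024.
- **[HH]** D. Hasler, I. Herbst, *On the self-adjointness and domain of Pauli–Fierz type Hamiltonians*, Rev. Math. Phys. 20 (2008); arXiv:0707.1713.
- **[Hi]** F. Hiroshima, *Self-adjointness of the Pauli–Fierz Hamiltonian for arbitrary values of coupling constants*, Ann. Henri Poincaré 3 (2002).
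- **[HS]** M. Hübner, H. Spohn, *Radiative decay: nonperturbative approaches*, Rev. Math. Phys. 7 (1995).
- **[JP]** V. Jakšić, C.-A. Pillet, *On a model for quantum friction II*, Commun. Math. Phys. 176 (1996).
- **[Si]** I. M. Sigal, *Ground state and resonances in the standard model of the non-relativistic QED*, J. Stat. Phys. 134 (2009); arXiv:0806.3297.
- **[Sp]** H. Spohn, *Asymptotic completeness for Rayleigh scattering*, J. Math. Phys. 38 (1997), 2281–2296.
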